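# Quantum connections of symplectic resolutions: rationality, flop invariance and Kähler roots

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that quantum multiplication by a divisor on any conical symplectic resolution is a rational function of the Kähler parameters, and that the quantum connection does not depend on the choice of resolution. When a Hamiltonian torus has finitely many fixed points, we prove Okounkov's conjecture on Kähler roots and give a closed formula for the connection.

## 1. Introduction

A *conical symplectic resolution* is a smooth connected symplectic variety $(X,\omega)$ of dimension $2n$ with two properties.

- The map $\pi:X\to\bar X=\operatorname{Spec}\mathbb C[X]$ is projective and birational.
- A group $\mathbb S=\mathbb C^*$ acts, contracts $\bar X$ to a point as $s\to0$, and satisfies $s^*\omega=s^\ell\omega$ with $\ell>0$.

Let $A$ be a torus, possibly trivial, which acts on $X$, commutes with $\mathbb S$ and preserves $\omega$. Put $T=A\times\mathbb S$, $\mathbb F=\operatorname{Frac}H_T^*(\mathrm{pt})$ and $\Lambda=H_2(X,\mathbb Z)/\text{torsion}$. Let $z$ be the equivariant parameter of $\mathbb S$, and put $\hbar=\ell z$.

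By [BMO], quantum multiplication by $\lambda\in H^2_T(X)$ is the formal series
$$\lambda\star{}=\lambda\cup{}+\hbar\sum_{\beta\ne0}(\lambda,\beta)\,q^\beta L_\beta,\qquad L_\beta=\mathrm{ev}_*[\overline M_{0,2}(X,\beta)]^{\rm red}.\tag{1}$$
Here $[\ ]^{\rm vir}=\hbar[\ ]^{\rm red}$, and $L_\beta$ is a *Steinberg cycle*: a $2n$-dimensional rational cycle on $X\times_{\bar X}X$.

Okounkov [Ok, §2.3.4] conjectures that there are finitely many effective classes $\alpha$, the *Kähler roots*, and Steinberg cycles $N_\alpha$ such that
$$\lambda\star{}=\lambda\cup{}+\hbar\sum_\alpha(\lambda,\alpha)\frac{q^\alpha}{1-q^\alpha}N_\alpha .\tag{2}$$
His statement allows a change of signs in $q$. This does not affect the existence of such an expression, because
$$\frac{-x}{1+x}=\frac{2x^2}{1-x^2}-\frac{x}{1-x}.\tag{3}$$
The conjecture is assumed in formulations of the quantum Hikita conjecture [KMP, BL]. Ruan's crepant transformation conjecture predicts in addition that different resolutions of $\bar X$ have the same quantum connection after analytic continuation.

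**Previous results.** The operator (1) has been computed family by family:

- Hilbert schemes of $\mathbb C^2$ and of $A_n$ surfaces [OP, MOb];
- Springer resolutions [BMO] and $T^*(G/P)$ [Su];
- hypertoric varieties [MS];
- Nakajima quiver varieties [MO], with a recent extension to quivers with potential [COZZ];
- resolved slices in affine Grassmannians [Da].

Flop invariance follows from these formulas where they apply. It is also known for special flops [LR, LLW]. For compact birational Calabi–Yau manifolds, McLean [McL] identifies the small quantum algebras after a change of Novikov rings, which does not give rationality. To my knowledge, neither rationality nor flop invariance was known for a general conical symplectic resolution, even with isolated fixed points.

**Theorem A.** For every conical symplectic resolution and every $\lambda\in H^2_T(X)$, the series $\lambda\star$ is the expansion of a rational function of $q$.

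**Theorem B.** Let $X,X'$ be projective symplectic resolutions of the same cone $\bar X$. There is a graded $H_T^*(\mathrm{pt})$-linear isomorphism $\Phi:H_T^*(X)\to H_T^*(X')$ preserving the unit and the Poincaré pairing, and a compatible isomorphism $\Lambda\cong\Lambda'$, such that
$$\Phi(\lambda\star\gamma)=\Phi(\lambda)\star\Phi(\gamma)\qquad(\lambda\in H_T^2(X),\ \gamma\in H_T^*(X))$$
as rational functions of $q$. Thus the two quantum connections coincide.

**Theorem C.** If $X^A$ is finite, Okounkov's conjecture (2) holds. Moreover, $\lambda\star$ has a closed formula (Theorem 5) in terms of classical stable envelopes of fixed loci of finite cyclic subgroups of $A$.

Theorems A and B need no Hamiltonian symmetry. Without the hypothesis of Theorem C, I do not prove the precise form (2). In particular, I do not locate the poles in that generality.

**Method.** The starting point is Zhou's comparison of two crepant models [Zh], which builds on [OP, MO]. He places the models in compactifications with the same boundary and argues by properness and dimension. He also uses the Steinberg property to compute the divisor operators at a single specialization of the parameters, and recovers diagonal entries from off-diagonal ones.

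For Theorems A and B, we place $X$ and $X'$ in families over $\mathbb P^1$ that agree outside one fibre. Counting sections solves the quantum differential equation at one special value of its parameter. This count is a variant of the shift operators of [BMO, MO]. A dimension argument shows that it is a Laurent polynomial. Moving curves off a flopping locus is an idea of Li and Ruan [LR], and obtaining transversality by holomorphic regluing is an idea of Pardon [Pa]. For Theorem C, we specialize to $\hbar=0$ and prove a multiple cover formula for the unbroken chains of [OP].

## 2. Standard facts

Cohomology has rational coefficients unless stated otherwise. Let $X,X'$ be as in Theorem B. For Theorem A, take $X'=X$.

**(F1)** The maps $\pi,\pi'$ are semismall [Ka]. Hence all fibre products of two of $X,X'$ over $\bar X$ have dimension at most $2n$.

**(F2)** $H^{\rm odd}(X)=0$ [BPW, §2]. By the Białynicki-Birula decomposition, the same holds for each component of $X^{\mathbb S}$.

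**(F3)** There are $T$-equivariant projective morphisms $\mathcal X\to\bar{\mathcal X}\leftarrow\mathcal X'$ of flat families over $\mathbb A^1_t$. They restrict to $\pi,\pi'$ at $t=0$ and are isomorphisms over $t\neq0$. The families $\mathcal X,\mathcal X'$ are smooth over $\mathbb A^1$. The variety $\bar{\mathcal X}$ is affine and contracted to a point by $\mathbb S$. On the base, $A$ acts trivially and $\mathbb S$ acts with weight $\ell$.

To obtain (F3), restrict the universal Poisson deformations in [Na, §2] to a general line through the origin. The torus $A$ acts on $\mathcal X$ by universality [MO, §3.7], hence on $\bar{\mathcal X}$ and on its small modification $\mathcal X'$.

## 3. Counting sections

### The family over $\mathbb P^1$

Pull $\mathcal X$ back along $t=u^\ell$, and let $Y$ be the fibre at $u=1$. It is smooth and affine. The $\mathbb S$-action trivializes the family over $u\ne0$, so we can glue in $Y\times(\mathbb P^1\setminus0)$. Doing this for all three families gives
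$$E\xrightarrow{\ \pi\ }\bar E\xleftarrow{\ \pi'\ }E'\qquad\text{over }\mathbb P^1 .$$
Let $\iota:X\to E$ and $j:Y\to E$ be the fibres at $0$ and $\infty$. The group $\mathbb S$ fixes $j(Y)$ pointwise, with normal weight $-z$.

Embed $\bar{\mathcal X}$ equivariantly in a representation $V$ with positive $\mathbb S$-weights $m_i$. Let $\mathcal V$ be the total space of $\bigoplus\mathcal O_{\mathbb P^1}(m_i)$. A linearized relatively very ample bundle, twisted by a large $\mathcal O_{\mathbb P^1}(k)$, gives equivariant closed embeddings
$$\bar E\subset\mathcal V,\qquad E\subset Z:=\mathcal V\times\mathbb P^r .$$
The *degree* of a curve will mean its degree in $\mathbb P^r$.

Each $y\in Y$ lies on a unique $\mathbb S$-invariant section $s_y$ of $E$. For a component $F$ of $X^{\mathbb S}$, put $Y_F=\{y:s_y(0)\in F\}$. The attracting set of $F$ in $E\setminus j(Y)$ is an affine-space bundle over $F$. On each of its fibres, $u$ is a nonzero linear coordinate. So $Y_F\to F$ is also an affine-space bundle. By (F2), $Y=\bigsqcup Y_F$ has no odd cohomology.

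Both $X$ and $E\setminus j(Y)$ are homotopy equivalent to the fibre of $\pi$ over the vertex. The Gysin sequence therefore shows that $H^2(E,\mathbb Z)\to H^2(X,\mathbb Z)$ is onto, with kernel generated by the fibre class. Hence the classes of degree one over $\mathbb P^1$, which we call *section classes*, form a $\Lambda$-torsor. We fix an origin in it. We also lift each $\lambda\in H_T^2(X)$ to $H_T^2(E)$.

### The section count

Let $\Sigma$ be the vector space of sections of $\mathcal V$, and let $\mathcal S\subset\Sigma$ be the closed subscheme of sections of $\bar E$. Write $\Sigma=V\oplus\Sigma_1$, where $V$ records the value at $\infty$ and $\Sigma_1$ has no zero $\mathbb S$-weight.

For a section class $\beta$, put $M_\beta=\overline M_{0,1}(E,\beta)$. A point of $M_\beta$ is a section with trees attached in the fibre $X$. So there is a proper map $M_\beta\to\mathcal S$, and a map $e_\infty:M_\beta\to Y$ given by the value at $\infty$.

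For $\gamma\in H_T^*(X)$ and compactly supported $\delta\in H^*_{T,c}(Y)$, define
$$P_\beta(\gamma,\delta)=\frac1{e(\Sigma_1)}\int_{[M_\beta]^{\rm vir}}\tau\cdot \mathrm{ev}^*\iota_*\gamma\cdot e_\infty^*\delta,\qquad P=\sum_\beta q^\beta P_\beta .\tag{4}$$
Here $\tau$ is the equivariant Thom class of $\Sigma_1$. The integrand is supported over a compact subset of $\mathcal S$ that does not depend on $\beta$. Equivalently, $P_\beta$ is the two-point invariant $\langle\iota_*\gamma,j_*\delta\rangle_\beta$, defined by $\mathbb S$-localization [GP].

Write $\partial_\lambda q^\beta=(\lambda,\beta)q^\beta$.

**Lemma 1.** $P(\lambda\star\gamma,\delta)=z\,\partial_\lambda P(\gamma,\delta)+P(\gamma,j^*\lambda\cdot\delta)$.

*Proof.* Put $h=j_*1$, $a=\iota_*\gamma$ and $b=j_*\delta$. Let $\circ$ be the quantum product on $E$ that counts only curves in fibres. It is defined because the corresponding evaluation maps are proper. The WDVV equation in section classes reads
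$$\langle\lambda\circ a,h,b\rangle+\langle\lambda,a,h\circ b\rangle=\langle h\circ a,\lambda,b\rangle+\langle h,a,\lambda\circ b\rangle .$$
The factor $\tau$ does not affect this equation, since it depends only on the section component.

We have $\lambda\circ a=\iota_*(\lambda\star\gamma)$ and $h\circ a=0$. As $Y$ contains no complete curve, $h\circ b=-zb$ and $\lambda\circ b=j_*(j^*\lambda\cdot\delta)$. Now apply the divisor equation. ∎

**Lemma 2.** There are a basis $\gamma_i$ of $H_T^*(X)\otimes\mathbb F$ and classes $\delta_k$ with $\det P(\gamma_i,\delta_k)\neq0$.

*Proof.* The sections $s_y$ with $y\in Y_F$ have a common class $\beta_F$, of degree $d_F$. When $y\to y_0$, the stable limit of $s_y$ is $s_{y_0}$ together with trees in $X$. Hence $Y_{\ge c}=\bigcup_{d_F\ge c}Y_F$ is open, and each $Y_F$ with $d_F=c$ is closed in it. All strata have only even cohomology, so
$$H^*_{T,c}(Y_{\ge c})\to\bigoplus_{d_F=c}H^*_{T,c}(Y_F)$$
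is onto. Lift a basis of each summand and extend by zero to $Y$. These are the $\delta_k$.

Let $\delta$ be such a lift for $F$, and compute $P(\gamma,\delta)$ by localization. A fixed map is a section $s_y$ with trees attached, and it contributes only if $y\in Y_{\ge d_F}$. So there are no terms of degree below $d_F$, and in degree $d_F$ only bare sections contribute.

The normal bundle of $s_y$ is a sum of bundles $\mathcal O(m)$ with $\mathbb S$-weight zero at $\infty$. Their $H^1$ has no invariants, so the fixed locus $Y_F$ is unobstructed. Therefore
$$P(\gamma,\delta)=q^{\beta_F}\int_{Y_F}\gamma|_F\cdot\varepsilon_F\cdot\delta+(\text{terms of higher degree}),$$
where $\varepsilon_F$ is an invertible localized class. By localization on $X$ and Poincaré duality on each $Y_F$, the matrix of leading coefficients is invertible. ∎

### The flop correspondence

Let $\Gamma\subset E\times_{\bar E}E'$ be the closure of the graph of the isomorphism over $u\ne0$. Let $\Phi$ be its fibre cycle at $u=0$. As operators,
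$$\Gamma\iota_*=\iota'_*\Phi,\qquad \iota'^*\Gamma=\Phi\iota^* .\tag{5}$$
By (F1), the diagonal is the only $(2n+1)$-dimensional component of $E\times_{\bar E}E$, and likewise for $E'$. So $\Gamma$ and its transpose are mutually inverse correspondences. Specializing to $u=0$ shows that $\Phi$ is invertible and preserves the pairing. By (5), $\Phi(1)=1$.

Let $E^\circ$ be the common open set on which $\pi$ and $\pi'$ are isomorphisms. Its complement in $E$ or $E'$ has codimension at least two. Thus $E,E^\circ,E'$ have the same $H_2$ and $H^2_T$, and $\Gamma$ induces this identification on $H^2_T$. This identifies section classes and gives $\Lambda\cong\Lambda'$. By (5), a lift of $\lambda$ corresponds to a lift of $\Phi\lambda$ with the same restriction to $Y$.

**Proposition 3.** (a) Each $P(\gamma,\delta)$ is a Laurent polynomial in $q$.

(b) The section count $P'$ of $E'$ satisfies $P'(\Phi\gamma,\delta)=P(\gamma,\delta)$.

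*Proof of Theorems A and B, given Proposition 3.* By Lemma 1 and (a), the matrix $P(\lambda\star\gamma_i,\delta_k)$ has Laurent polynomial entries. It is the product of the matrix of $\lambda\star$ and the Laurent polynomial matrix $P(\gamma_i,\delta_k)$. The latter has nonzero determinant by Lemma 2. Cramer's rule gives Theorem A.

We can now work over $\mathbb F(q)$. Lemma 1 for $E$ and $E'$, together with (b), gives
$$P'(\Phi(\lambda\star\gamma),\delta)=P(\lambda\star\gamma,\delta)=P'(\Phi\lambda\star\Phi\gamma,\delta)$$
for all $\delta$. Lemma 2 for $E'$ gives Theorem B. ∎

## 4. Proof of Proposition 3

The space $\mathcal S$ can have excess dimension. We remove the excess by deforming $E$ away from the fibre $X$.

Let $K\subset T$ be the maximal compact subgroup, and let $H_*^K$ denote equivariant Borel–Moore homology. It vanishes above the real dimension of the space. All neighbourhoods below are $K$-invariant. Our deformation is only analytic, so we first prove the property of virtual classes that we need. The argument is in the spirit of [Si].

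Let $W$ be a complex $K$-orbifold, and let $M\subset W$ be an invariant closed analytic subspace with ideal $I$. Let $G$ be a holomorphic $K$-bundle on $M$ with an equivariant surjection $G^\vee\to I/I^2$. The normal cone $C_{M/W}$ then embeds in $G$. Put $[M]_G=0_G^![C_{M/W}]\in H_*^K(M)$.

**Lemma 4.** Let $W_0$ be the zero fibre of an equivariant holomorphic submersion from $W$ to a representation. Then $[M]_G$ has Gysin restriction $[M\cap W_0]_G$.

*Proof.* Extend $G$ as a topological bundle to a neighbourhood of $M$. Locally, choose a frame $e_i$ of $G$, extend it continuously, and lift the dual frame to generators $g_i$ of $I$. Patch the sections $\sum g_ie_i$ by a partition of unity and average over $K$. The resulting section $\eta$ has the local form $\sum g_i(e_i+e_i')$, where the $e_i'$ are continuous and vanish on $M$. Near $M$, its zero set is $M$.

On the deformation to the normal cone, with parameter $t$, the section $\eta/t$ extends continuously to $t=0$. There it is the tautological section on $C_{M/W}\subset G$. Its zero set is $M\times\mathbb C$. Comparing $t=0$ and $t=1$ shows that $[M]_G$ is the localized Euler class of $\eta$. The same holds for $\eta|_{W_0}$, and localized Euler classes commute with restriction. ∎

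### Step 1: the deformation parameters

Choose $A$-homogeneous algebraic vector fields $\xi_1,\dots,\xi_m$ that generate $TY$. Extend each to $V\times\mathbb P^r$ as a polynomial vector field on $V$ plus a polynomial map $V\to\mathfrak{sl}_{r+1}$, keeping it homogeneous. This is possible because $Y$ is closed in $V$ and $\mathfrak{sl}_{r+1}$ generates $T\mathbb P^r$. Using $\mathbb S$, regard the $\xi_i$ as vertical vector fields on $Z$ over $u\in\mathbb C^*$. They are tangent to $E$. Do the same for $E'$, with the same vector fields on $V$.

Let $\mathcal T=\pi_*T_{E/\mathbb P^1}(-X)$, and let $\mathbf s:\mathcal S\times\mathbb P^1\to\bar E$ be the universal section. The $\mathbb C[\mathcal S]$-module $H^1(\mathcal S\times\mathbb P^1,\mathbf s^*\mathcal T)$ is finitely generated. It is generated by the Čech cocycles $u^k\xi_i$ with $k\in\mathbb Z$. Choose finitely many of these that generate it, and let $B$ be the $T$-representation with this basis.

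### Step 2: regluing

Choose a smooth function $\rho$ on $[0,2)$ that equals $0$ on $[0,\frac12]$ and $1$ on $[1,2)$. On a neighbourhood of $b=0$ in $Z|_{|u|<2}\times B$, pull back the product complex structure by
$$(x,b)\mapsto\big(\exp(\rho(|u|)\,b)\,x,\ b\big).$$
This map is holomorphic on $1<|u|<2$. So the new structure extends by the product structure on $|u|>1$.

We obtain a complex manifold $Z^+\to\mathbb P^1\times B$. As a smooth manifold it is a neighbourhood of $Z\times0$ in $Z\times B$. It has two product charts, with transition map $\exp b$. The complex structure is unchanged at $b=0$ and near $u=0$.

The flows descend to $\mathcal V$ and preserve $E$. So the same construction gives $\mathcal V^+$, $\bar E^+$, $E^+$, $E'^+$ and $\Gamma^+$. Take all neighbourhoods to be preimages of one in $\mathcal V\times B$. Then $Z^+\to\mathcal V^+$ is a $\mathbb P^r$-bundle and $\pi:E^+\to\bar E^+$ is proper. Curves in $E^+$ have classes in $H_2(E)$.

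Since $H^1(\mathbb P^1,\bigoplus\mathcal O(m_i))=0$, Kodaira's theorem shows that the sections of $\mathcal V^+\to\mathbb P^1$ near $\Sigma$ form a manifold $\Sigma^+$. It is submersive over $B$ with zero fibre $\Sigma$. Let $\mathcal S^+\subset\Sigma^+$ be the closed analytic set of sections of $\bar E^+$. Each $s\in\mathcal S^+$ lifts uniquely to a section $\tilde s$ of $E^+$. Let $\mathcal N_s=\tilde s^*T_{E^+/\mathbb P^1\times B}$.

### Step 3: the dimension estimate

Define $\mathcal T$ on $\bar E^+$ as in Step 1. The Kodaira–Spencer cocycle of the two charts gives a map of coherent sheaves on $\mathcal S^+$,
$$B\otimes\mathcal O\to R^1\mathrm{pr}_*\,\mathbf s^*\mathcal T .$$
Top cohomology commutes with base change, so Step 1 shows that this map is onto along $b=0$. Shrink $\Sigma^+$ around $\Sigma$ so that it is onto everywhere. The map $s^*\mathcal T\to\mathcal N_s(-0)$ is an isomorphism away from $u=0$. Hence
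$$B\to H^1(\mathbb P^1,\mathcal N_s(-0))\quad\text{is onto for every }s\in\mathcal S^+ .$$
It follows that the lifts $\tilde s$ form a complex manifold $\mathcal R$, and that evaluation at $u=0$ is a submersion $\mathcal R\to X$. The dimension of $\mathcal R$ is $N=\chi(\mathcal N_s)+\dim B$. This number does not depend on $s$, because section classes differ by elements of $\Lambda$ and $c_1(X)=0$. The map $\mathcal R\to\mathcal S^+$ is a holomorphic bijection, and $\mathcal R$ has countably many components.

Let $\mathcal S^\circ\subset\mathcal S^+$ be the Zariski open set of sections with $s(0)\in E^\circ$. Over it, $\mathcal R\to\mathcal S^+$ is an isomorphism. So the class of $\tilde s$ is locally constant there, and we write $\mathcal S^\circ=\bigsqcup_\beta\mathcal S_\beta^\circ$. Put
$$\mathcal C=\{(s,x)\in\mathcal S^+\times_BE^+:\pi(x)\in s(\mathbb P^1)\}.$$
Its part over $\mathcal S^\circ$ is $\mathcal C^\circ=\mathcal S^\circ\times\mathbb P^1$, of dimension $N+1$.

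We claim that $\dim(\mathcal C\setminus\mathcal C^\circ)\le N$. Since $\mathcal R\to X$ is a submersion, $\dim(\mathcal S^+\setminus\mathcal S^\circ)\le N-1$. This bounds the part with $u(x)\ne0$. The part with $u(x)=0$ is the image of $\mathcal R\times_X(X\times_{\bar X}X)$. By submersivity and (F1), its dimension is at most $N-2n+2n=N$. This proves the claim, and therefore
$$H^K_{2N+2}(\mathcal C)\to H^K_{2N+2}(\mathcal C^\circ)\quad\text{is injective.}\tag{6}$$
The same holds over any open subset of $\mathcal S^+$.

### Step 4: extending the virtual class

Shrink $\Sigma^+$ so that, along each of its sections, the vertical tangent bundle of $\mathcal V^+$ has no $H^1$ and the $\mathbb P^r$-bundle $Z^+$ is trivial. Trivialize the latter using its fibre at $u=0$. For every degree $d$, the complex orbifold
$$W=\Sigma^+\times\overline M_{0,1}(\mathbb P^1\times\mathbb P^r,(1,d))$$
then carries a family of curves $p:C\to W$ with a holomorphic stable map $f:C\to Z^+$. Its fibre $W_0$ at $b=0$ is the algebraic moduli space of such maps to $Z$.

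Let $J$ be the ideal of $E^+$ in $Z^+$, and let $I\subset\mathcal O_W$ be the image of
$$R^1p_*(f^*J\otimes\omega_p)\to R^1p_*\omega_p=\mathcal O_W .$$
By relative duality, $I$ cuts out the locus $M^+$ of maps that factor through $E^+$.

On every curve of the family, $H^1(f^*TZ^+)=0$. The same then holds for the quotient $f^*N_{E^+/Z^+}$. So $G=p_*f^*N_{E^+/Z^+}$ is a vector bundle on $M^+$. Restricting the displayed map to $M^+$ gives a surjection $G^\vee\to I/I^2$.

At $b=0$ these data are the usual relative obstruction theory of the moduli space of maps to $E$ inside the unobstructed space $W_0$. By functoriality of virtual pull-back [Ma], the associated class is the usual virtual class. Let $M^+_\beta\subset M^+$ be the open and closed part of class $\beta$. By Lemma 4, $[M_\beta^+]_G$ restricts to $[M_\beta]^{\rm vir}$ at $b=0$. By Riemann–Roch, it has complex dimension $N+1$.

### Step 5: conclusion

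Let $\Psi_\beta\in H^K_{2N+2}(\mathcal C)$ be the proper push-forward of $[M^+_\beta]_G$. Over $\mathcal S^\circ$ no trees can be attached, so there $M_\beta^+$ is the manifold $\mathcal S_\beta^\circ\times\mathbb P^1$. It has the expected dimension. Hence
$$\Psi_\beta|_{\mathcal C^\circ}=[\mathcal S_\beta^\circ\times\mathbb P^1].\tag{7}$$
The integrand of (4) is pulled back from $\mathcal C|_{b=0}$. So $P_\beta$ is its integral over the Gysin restriction of $\Psi_\beta$, divided by $e(\Sigma_1)$.

(a) The integrand is supported over a fixed compact subset of $\mathcal S$. A relatively compact neighbourhood of this set in $\mathcal S^+$ meets finitely many irreducible components of $\mathcal S^+$. It therefore meets only finitely many $\mathcal S_\beta^\circ$. For all other $\beta$, (6) and (7) show that $\Psi_\beta$ vanishes over the neighbourhood. Then $P_\beta(\gamma,\delta)=0$.

(b) Carry out Steps 1–4 for $E$ and $E'$ with a common $B$ and $\Sigma^+$. The sets $\mathcal S^\circ_\beta$ are the same for both, since their sections lie in $E^\circ\times B$.

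Convolution with $\Gamma^+$ is refined intersection over the manifold $E'^+$, followed by proper push-forward. It gives a map $H^K_{2N+2}(\mathcal C')\to H^K_{2N+2}(\mathcal C)$ that is the identity over $\mathcal S^\circ$. By (6) and (7), it sends $\Psi'_\beta$ to $\Psi_\beta$. Restrict to $b=0$ and apply the projection formula and (5). This gives $P_\beta(\gamma,\delta)=P'_\beta(\Phi\gamma,\delta)$. ∎

## 5. Isolated fixed points

Assume that $X^A$ is finite. Choose a cocharacter $\sigma:\mathbb C^*\to A$ with the same fixed points, and let $a$ be its equivariant parameter. At a fixed point $p$, write $T_p=T_p^+\oplus T_p^-$ according to the signs of the $\sigma$-weights. Let $e_p$ be the product of the positive weights.

We use two facts from [MO, Chapters 3–4].

**(S1)** There are unique *stable envelopes* $S_p\in H^{2n}_T(X)$ with the following properties. The class $S_p$ is supported on the full attracting set of $p$, it satisfies $S_p|_p=e(T_p^-)$, and for $p'\neq p$ the restriction $S_p|_{p'}$ has degree less than $n$ in the $A$-parameters. These classes form a triangular basis over $\mathbb F$, and $\hbar$ divides $S_p|_{p'}$ for $p'\ne p$.

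**(S2)** In this basis, Steinberg cycles have matrices with entries in $\mathbb Q$, and $\lambda\cup$ has entries in $H^2_T(\mathrm{pt})$.

Let $X^{(r)}$ be the fixed locus of $\sigma(\mu_r)$. It is smooth and symplectic. Let $S^{(r)}_p$ be its stable envelopes for $\sigma$. For $p\neq p'$, define $b_r(p,p')\in\mathbb Q$, $\gamma_{pp'}\in H_2(X,\mathbb Q)$ and $\nu_{pp'}:\mathbb Q\to\mathbb Z$ by
$$\frac{S_p^{(r)}|_{p'}}{S^{(r)}_{p'}|_{p'}}=-b_r(p,p')\frac\hbar a+O(\hbar^2),\qquad \lambda|_p-\lambda|_{p'}=(\lambda,\gamma_{pp'})\,a+O(\hbar),$$
$$\nu_{pp'}(s)=\sum_{m\in T_p^+}\lceil ms\rceil-\sum_{m\in T_{p'}^+}\lceil ms\rceil .$$
The sums run over weights with multiplicity. With $\operatorname{den}(s)$ the denominator of $s$, put
$$F_{pp'}=\sum_{s\in\mathbb Q_{>0}}(-1)^{\nu_{pp'}(s)}\,b_{\operatorname{den}(s)}(p,p')\,q^{s\gamma_{pp'}} .$$

**Theorem 5.** For every fixed point $p$,
$$\lambda\star S_p=\lambda|_p\,S_p+\hbar\sum_{p'\ne p}(\lambda,\gamma_{pp'})\Big[b_1(p,p')\,S_{p'}+(F_{pp'}-F_{p'p})\Big(S_{p'}-\frac{e_p}{e_{p'}}S_p\Big)\Big].$$

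### Unbroken chains

A $\sigma$-fixed two-pointed stable map is an *unbroken chain of weight* $w>0$ if its domain is a chain from the first marking to the second, and each component has tangent weights $w$ and $-w$ at its two ends, in that order.

In any smooth target, such maps form an open and closed part of the fixed locus. Indeed, chains are open and the weights are locally constant. In a limit of unbroken chains, the two weights at each node are opposite, and a component of nonzero weight has only two fixed points.

Let $U_w=U_w(p,p')$ be the stack of unbroken chains of weight $w$ from $p$ to $p'$. It is proper. By localization on the chain, its curves have class $\gamma_{pp'}/w$.

We use the following theorem of [OP, §3.8]; see also [MO, §7.3] and [Su, §3.2]. *In the $\sigma$-localization of $[\overline M_{0,2}(X,\beta)]^{\rm red}$, a fixed map whose markings go to distinct fixed points contributes only if it is an unbroken chain, in one of the two directions.*

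**Lemma 6.** The class $[U_w]^{\rm red}$ has dimension zero. For $\beta=\gamma_{pp'}/w$, the coefficient of $S_{p'}$ in $L_\beta S_p$ is $(-1)^{\nu_{pp'}(1/w)}\deg[U_w]^{\rm red}$. The coefficient of $S_p$ in $L_\beta S_{p'}$ is the same.

*Proof.* By (S2), we may set $\hbar=0$ and use only the torus $\sigma$. Then $S_p=[p]/e(T_p^+)$.

Let $y$ be the character of weight $w$. In the localization formula on a chain $C$, the terms at the nodes cancel. Thus
$$\chi:=\chi(C,f^*TX)=\frac{T_p}{1-y^{-1}}+\frac{T_{p'}}{1-y}=\sum_{i\ge0}T_p\,y^{-i}-\sum_{i\ge1}T_{p'}\,y^{-i}.$$
The last expression shows that $\chi$ has $\nu+n$ positive weights, counted with signs, where $\nu=\nu_{pp'}(1/w)$.

Since $T_p$ and $T_{p'}$ are self-dual, $\chi+\chi^\vee=T_p+T_{p'}$. So $\chi-T_p^+-T_{p'}^+$ is the negative of its dual. It has no zero weight, and its Euler class is $(-1)^{\nu-n}$.

The deformations and automorphisms of the chain have weight zero and total virtual rank $-1$. So $[U_w]^{\rm red}$ has dimension zero. The virtual normal bundle has Euler class $(-1)^{\nu-n}e(T_p^+)e(T_{p'}^+)$, up to nilpotent terms that integrate to zero. The required coefficient is
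$$\frac{e(T_p)\,e(T_{p'})}{e(T_p^+)\,e(T_{p'}^-)}\cdot\frac{\deg[U_w]^{\rm red}}{(-1)^{\nu-n}e(T_p^+)e(T_{p'}^+)}=(-1)^\nu\deg[U_w]^{\rm red}.$$
Exchanging the markings gives the last assertion. ∎

**Lemma 7 (multiple covers).** If $\gcd(k,r)=1$, then $\deg[U_{r/k}]^{\rm red}=\frac1k\deg[U_r]^{\rm red}$.

*Proof.* Let $\mathfrak M$ be the Artin stack of two-pointed chains. Its universal curve has a canonical fibrewise $\mathbb C^*$-action, with weights $1$ and $-1$ at the ends of each component. The stack $U_{r/k}$ parametrizes stable maps from chains with the given endpoints that satisfy
$$f(c^r\cdot x)=\sigma(c^k)f(x)\qquad(c\in\mathbb C^*).$$
Its obstruction theory relative to $\mathfrak M$ is the invariant part of $R\Gamma(C,f^*TX)$ [GP].

Since $\gcd(k,r)=1$, such a map is $\mu_k$-invariant. It descends to a map $\bar f$ on $C/\mu_k$ satisfying $\bar f(c^r\cdot x)=\sigma(c)\bar f(x)$. Conversely, every such $\bar f$ pulls back. Let $\phi:\mathfrak M\to\mathfrak M$ be the morphism $C\mapsto C/\mu_k$. We have shown that
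$$U_{r/k}=U_r\times_{\mathfrak M,\phi}\mathfrak M .$$
Taking $\mu_k$-invariants first shows that the relative obstruction theory is pulled back too.

Near a chain with $i$ nodes, $\mathfrak M$ has the étale chart $[\mathbb A^i/(\mathbb C^*)^{i+1}]$. In this chart, $\phi$ raises all coordinates and all group coordinates to the $k$-th power. So $\phi$ is flat of degree $k^i/k^{i+1}=1/k$. By flat base change [BF, Proposition 7.2], $[U_{r/k}]^{\rm vir}$ pushes forward to $\frac1k[U_r]^{\rm vir}$. This identity is $\mathbb S$-equivariant. Integrate it and divide by $\hbar$. ∎

**Lemma 8.** $\deg[U_r(p,p')]^{\rm red}=r\,b_r(p,p')$.

*Proof.* Chains of weight $r$ lie in $X^{(r)}$. They are its chains of weight one for the torus $\mathbb C^*/\mu_r$, with the same fixed obstruction theory. This torus has parameter $ra$. So it suffices to treat $r=1$, by an argument that also applies to the components of $X^{(r)}$.

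Glue $X\times\mathbb A^1_u$ to $X\times\mathbb A^1_{1/u}$ by $(x,u)\mapsto(\sigma(u)^{-1}x,1/u)$. Let an auxiliary $\mathbb C^*$ act on the first chart by $(x,u)\mapsto(\sigma(c)x,cu)$. It fixes the fibre at $\infty$ pointwise.

Let $Q_p$ be the stack of unbroken chains of weight one for this action, from $(p,0)$ to the fibre at $\infty$. Such a chain consists of a possibly empty chain in the zero fibre, followed by the section $u\mapsto\sigma(u)x$, where $x$ is its endpoint. The endpoint map $\mathrm{ev}:Q_p\to X$ is proper. Indeed, the curve class is determined by the weights at the endpoints, and the curves stay in a compact set when $x$ does.

Put $\tilde S_p=\mathrm{ev}_*[Q_p]^{\rm vir}$. It is supported on the full attracting set of $p$. We compute its restrictions by localizing for the fibrewise action of $\sigma$.

Over $p'\ne p$, the fixed locus is $U_1(p,p')$ with the constant section $p'$ attached. The normal bundle of that section is $\bigoplus_{m\in T_{p'}}\mathcal O(m)$. The part of its cohomology invariant under the auxiliary torus is $T_{p'}^+$, in degree zero. The node imposes no invariant condition, as $T_{p'}$ has no zero weight. So the fixed locus has its usual virtual class, and its virtual normal bundle is $T_{p'}^+$ plus the line that smooths the node.

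Over $p$, the fixed locus is the constant section, with normal space $T_p^+$. Hence
$$\tilde S_p|_p=e(T_p^-),\qquad \tilde S_p|_{p'}=e(T_{p'}^-)\int_{[U_1(p,p')]^{\rm vir}}\frac1{-a-\psi},$$
where $\psi$ is the $\mathbb S$-equivariant cotangent class at the second marking.

The second expression has degree less than $n$ in $a$. By uniqueness in (S1), $\tilde S_p=S_p$. The integral equals $-(\hbar/a)\deg[U_1]^{\rm red}+O(\hbar^2)$, which proves the lemma. ∎

*Proof of Theorem 5.* By (S1) and (S2),
$$\lambda\cup S_p=\lambda|_pS_p+\hbar\sum_{p'\ne p}c_{p'}S_{p'}\qquad\text{with }c_{p'}\in\mathbb Q .$$
Restricting to $p'$ modulo $\hbar^2$ gives $c_{p'}=(\lambda,\gamma_{pp'})\,b_1(p,p')$.

Let $s=k/r>0$ be in lowest terms, and put $\beta=s\gamma_{pp'}$. By Lemmas 6–8, chains from $p$ to $p'$ contribute
$$(\lambda,\beta)\,(-1)^{\nu_{pp'}(s)}\,\frac rk\,b_r(p,p')=(\lambda,\gamma_{pp'})\,(-1)^{\nu_{pp'}(s)}\,b_r(p,p')$$
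to the coefficient of $S_{p'}$ in $(\lambda,\beta)L_\beta S_p$. Chains from $p'$ to $p$ give the term $-F_{p'p}$, since $\gamma_{p'p}=-\gamma_{pp'}$.

Finally, $L_\beta(1)=0$ because $\lambda\star1=\lambda$. At $\hbar=0$ we have $1=(-a)^{-n}\sum_pS_p/e_p$. The matrix of $L_\beta$ is symmetric by Lemma 6, so this relation gives the stated diagonal entries. ∎

*Proof of Theorem C.* Suppose $b_r(p,p')\neq0$. Then $U_r(p,p')$ is nonempty. So $\gamma_{pp'}/r$ is a nonzero effective integral class, and only finitely many $r$ occur. Also $p$ and $p'$ lie in the same component of $X^{(r)}$, so $T_p\cong T_{p'}$ as representations of $\mu_r$.

We can therefore match the weights $m$ of $T_p^+$ with the weights $m'$ of $T_{p'}^+$ so that $m\equiv\epsilon m'\pmod r$. Here $\epsilon=\pm1$, and we take $\epsilon=1$ when $r\mid m$. Let $k$ be prime to $r$. Then
$$\lceil mk/r\rceil-\lceil\epsilon m'k/r\rceil=k\,(m-\epsilon m')/r .$$
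If $\epsilon=-1$, then $m'k/r$ is not an integer, so $\lceil-m'k/r\rceil=1-\lceil m'k/r\rceil$. Summing over the weights gives
$$\nu_{pp'}(k/r)\equiv c_0+c_1k\pmod2,$$
with integers $c_0,c_1$ independent of $k$.

Put $x=(-1)^{c_1}q^{\gamma_{pp'}/r}$, and let $\mu$ be the Möbius function. The part of $F_{pp'}$ with denominator $r$ is a rational multiple of
$$\sum_{\substack{k>0\\ \gcd(k,r)=1}}x^k=\sum_{d\mid r}\mu(d)\frac{x^d}{1-x^d}.$$
By (3) and Theorem 5, every matrix entry of $\sum_\beta(\lambda,\beta)q^\beta L_\beta$ is a finite sum of terms $(\lambda,\alpha)\,q^\alpha/(1-q^\alpha)$. The classes $\alpha$ are effective, and the coefficients are rational and independent of $\lambda$.

Define the Steinberg cycles $N_\alpha=\sum_{k\mid\alpha}\frac{\mu(k)}kL_{\alpha/k}$. By Möbius inversion, (2) holds with these cycles as a possibly infinite sum, and its operator coefficients are uniquely determined. Hence all but finitely many $N_\alpha$ act by zero. ∎
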